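# Finite-time blow-up for the three-dimensional Vaigant–Kazhikhov model

Claude

*Autonomous unpublished manuscript*

**Abstract.** In two dimensions, the compressible Navier–Stokes equations with constant shear viscosity and bulk viscosity $\rho^\beta$ have global strong solutions for arbitrarily large data once $\beta$ is large enough. We prove that this is false in three dimensions. For every adiabatic exponent and all sufficiently large $\beta$, an open set of spherically symmetric data with strictly positive density produces infinite density in finite time. There is no external force, and the energy can be arbitrarily small. The singularity is a collapsing bubble, and the large bulk viscosity is what drives it.

## 1. Introduction

The Vaigant–Kazhikhov model is
$$
\rho_t+\operatorname{div}(\rho\mathbf u)=0,\qquad
\rho(\mathbf u_t+\mathbf u\cdot\nabla\mathbf u)+\nabla P=\mu\Delta\mathbf u+\nabla\big((\mu+\lambda)\operatorname{div}\mathbf u\big),\tag{1}
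$$
with $P=A\rho^\gamma$, $\lambda=b\rho^\beta$, and constants $\mu,b,A>0$.

**Known regularity results.** In two dimensions, Vaigant and Kazhikhov [1] proved global regularity for large data when $\beta>3$. Huang–Li [2] and Fan–Li–Li [3] reached $\beta>4/3$. Lei and Wang [4] obtained that range for nematic liquid crystal flows in the plane and the half-plane. For (1), Fan–Jiang–Li–Lü [5] have since reached $\beta>1$, and the endpoint $\beta=1$ is treated in [6, 7].

The natural question is whether a large exponent $\beta$ also gives global regularity in three dimensions. Large global strong solutions are known for axisymmetric flows in domains that exclude the axis [8]. Guo, Wang and Wang obtained spherically symmetric weak solutions for $0\le\beta\le\gamma$ (see the account in [9]).

**Known singularities.** For constant viscosities, Merle, Raphaël, Rodnianski and Szeftel [10] constructed three-dimensional implosions; see also [11, 12, 13]. These constructions perturb self-similar Euler solutions, need $\gamma<1+2/\sqrt3$, and give sets of data of finite codimension. Chen, Liu and Zhu [14] treat viscosities proportional to a small power of $\rho$, for which viscosity is still a perturbation. For a different viscosity law, Huang and Li [15] found breakdown by vacuum formation at a boundary. None of these results covers (1) with large $\beta$.

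We answer the question in the negative. Consider (1) in $\mathbb R^3$ with $(\rho,\mathbf u)\to(\bar\rho,0)$ at infinity. Let $T^*$ be the lifespan of the $H^5$ solution.

**Theorem.** *There is an absolute constant $\beta_0$ with the following property. Let $\beta\ge\beta_0$ and $1\le\gamma<\beta$, and let $\mu,b,A,\bar\rho,\eta>0$ be arbitrary. There is a set of data $(\rho_0-\bar\rho,\mathbf u_0)$, open in the spherically symmetric subspace of $H^5(\mathbb R^3)$ and containing $C_c^\infty$ data, for which the energy is less than $\eta$, $T^*<\eta$, and:*

1. *$\|\rho(t)\|_{L^\infty}\ge c\,(T^*-t)^{-\kappa}$ on $[0,T^*)$, for some $c,\kappa>0$.*
2. *On $[0,T^*)$ we have $\rho\ge\bar\rho/2$ everywhere and $\rho(0,t)\le2\bar\rho$. The density is bounded outside each neighbourhood of the origin.*
3. *$\limsup_{t\uparrow T^*}(T^*-t)^{1/2}\|\mathbf u(t)\|_{L^\infty}=\infty$.*

To my knowledge, this is the first singularity from smooth positive data for (1) in the range of $\beta$ where the two-dimensional problem is regular. It also appears to be the first viscous implosion for large $\gamma$.

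With a constant director, these flows solve the liquid crystal system of [4]. Their restrictions to a half-space satisfy the slip conditions. Hence the three-dimensional analogues of Theorems 1.2 and 1.4 of [4] fail as well.

The constant $\beta_0$ given by the proof is enormous, and we do not optimize it. Stability is asserted only under spherically symmetric perturbations.

**The mechanism.** In Rayleigh's solution [16], an incompressible liquid falls into a cavity of radius $a$, and the inward impulse $Z=\int\rho|u|\,dr$ grows like $a^{-1/2}$. We replace the cavity by light fluid. The fluid swept up by the moving wall is compressed to $\rho^\beta\approx Z$. When $a$ shrinks by a fixed factor, $Z$ changes by a bounded factor, so the wall density changes only by a factor $1+O(1/\beta)$. The wall therefore stays almost incompressible at every scale. Light fluid transmits almost no impulse, so the centre stays light. We turn this into an induction on scales; no self-similar profile is needed.

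Three tools are borrowed. Identity (10) is the radial form of the identity underlying [1, 2, 4]. The maximum principle in Lemma 1 adapts the one-dimensional "active potential" argument of [17]. Lemma 4 uses an effective velocity as in [18].

## 2. Setting

We use the classical local theory [19]. If $(\rho_0-\bar\rho,\mathbf u_0)\in H^5$ and $\inf\rho_0>0$, there is a unique maximal solution with $\rho>0$,
$$(\rho-\bar\rho,\mathbf u)\in C([0,T^*);H^5),\qquad \mathbf u\in L^2_{\rm loc}([0,T^*);H^6).$$
If $T^*<\infty$, then $\|(\rho-\bar\rho,\mathbf u)\|_{H^5}+\|1/\rho\|_{L^\infty}$ is unbounded. By uniqueness, spherical symmetry is preserved. We write $\mathbf u=u(r,t)x/r$.

### Normalization

After rescaling density and time, we may assume
$$\bar\rho=1,\qquad \nu(\rho):=2\mu+\lambda=\nu_0+\beta\rho^\beta,\qquad \nu_0>0.$$
If $(\rho,\mathbf u)$ solves (1) with pressure coefficient $\ell^2A$, then $(\rho,\ell^{-1}\mathbf u)(x/\ell,t/\ell^2)$ solves it with coefficient $A$. The energy is multiplied by $\ell$ and the lifespan by $\ell^2$. It therefore suffices to prove assertions 1–3 for $0<A\le1$, with energy and lifespan bounded independently of $A$.

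Set
$$D=\operatorname{div}\mathbf u,\qquad G=\nu D-P,\qquad \theta(\rho)=\nu_0\log\rho+\rho^\beta.$$
A dot denotes the material derivative. Since $\mathbf u$ is curl-free,
$$\rho\dot{\mathbf u}=\nabla G,\qquad \dot\theta+P=-G.\tag{2}$$
The energy, divided by $4\pi$, is
$$E(t)=\int_0^\infty\Big(\tfrac12\rho u^2+\rho\int_1^\rho\frac{P(s)-P(1)}{s^2}\,ds\Big)r^2dr.$$
It is nonincreasing, and both its terms are nonnegative.

### Constants

Let $g=1+10^{-7}$ and $B=e^{6000}$. Fix an integer $j$ with $g^j\ge200B^7$, and put
$$\Lambda=4g^j,\qquad L=2\cdot64^{j+2},\qquad \delta=\frac1{6\Lambda(16B)^j}.$$
These constants are absolute. We choose $\beta_0\ge6$ next, and a large parameter $R$ last. The following conventions apply.

- $\varepsilon$ denotes positive numbers that depend only on $\beta$ and tend to $0$ as $\beta\to\infty$. Finitely many smallness conditions on them determine $\beta_0$.
- $C_*$ denotes constants that depend only on $\beta,\gamma,\nu_0$.
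- $o(1)$ refers to $R\to\infty$ with $\beta,\gamma,\nu_0$ fixed. It is uniform in all other variables, including $A$ and the induction index.

### The data

Put $U=\Lambda R^{\beta-1}$. We assume:

- **(D1)** $\inf\rho_0>1-1/R$ and $\sup\rho_0<R$.
- **(D2)** For $r\le1+1/R$, we have $\rho_0<1+1/R$ and $|\nabla\mathbf u_0|<1$. For $1+2/R\le r\le R$, we have $\rho_0>R-1$.
- **(D3)** $\sup\nu(\rho_0)\operatorname{div}\mathbf u_0<1$.
- **(D4)** $E(0)<RU^2$ and $-\int_0^\infty\rho_0u_0\,dr>RU/2$.

These conditions are open in $H^5$. To satisfy them, choose a smooth $\rho_0$ with $1\le\rho_0\le R-\frac12$. Let it equal $R-\frac12$ on $[1+2/R,R]$ and $1$ outside $(1+1/R,R+1)$.

Take $u_0=-U\chi(r)/r^2$ with $\chi$ smooth. Here $\chi$ vanishes up to $1+1/R$, increases to $1$ at $1+2/R$, equals $1$ up to $R+1$, and then decreases to $0$ on a bounded interval. Since $\operatorname{div}\mathbf u_0=-U\chi'/r^2$, (D3) holds if the decrease is slow enough. The kinetic energy is at most $RU^2/2$, and the potential energy is $O(R^{\beta+4})=o(RU^2)$. Finally, $-\int\rho_0u_0\,dr=(1+o(1))RU$.

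From now on we consider any data satisfying (D1)–(D4), and times
$$0\le t<T_0:=\min\{T^*,1/R\}.$$

### Mass coordinates

Label particles by $m=3\int_0^r\rho s^2ds$. For functions of $(m,t)$, time derivatives are taken at fixed $m$. Then
$$V(m,t):=r(m,t)^3=\int_0^m\frac{dm'}\rho,\qquad r_t=u,\qquad u_t=3r^2G_m.$$
We call $\int_S dm/\rho$ the *volume* of a set $S$ of labels.

Initially, the label at radius $1+1/R$ exceeds $1$, the label at $1+2/R$ is at most $4+o(1)$, and the label at $R$ exceeds $R^3$. Hence at $t=0$,
$$
\begin{aligned}
&V(m,0)=(1+o(1))m,\quad |u|\le r&&(m\le1),\\
&\rho(m,0)>R-1&&(5\le m\le R^3),\\
&V(m,0)-V(1,0)\le o(1)+m/(R-1)&&(1\le m\le R^3).
\end{aligned}\tag{3}
$$

## 3. Basic estimates

**Lemma 1.** *For $t<T_0$ we have $G\le2$. Consequently $D\le K:=\sup_{s>0}(2+s^\gamma)/\nu(s)<\infty$.*

*Proof.* The matrix $\nabla\mathbf u$ is symmetric, so $\dot D=\operatorname{div}(\nabla G/\rho)-|\nabla\mathbf u|^2$. Since $|\nabla\mathbf u|^2\ge D^2/3$,
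$$\dot G-\nu\operatorname{div}(\nabla G/\rho)\le S:=\gamma PD-(\nu/3+\rho\nu')D^2.$$
Where $G>0$ we have $0<P<\nu D$, so $S\le(\gamma\nu-\rho\nu')D^2$. Because $\gamma<\beta$, this is nonpositive for $\rho\ge C_*$. For smaller densities, $S\le3\gamma^2P^2/(4\nu)\le C_*$. Thus $S\le C_*$ wherever $G>0$.

Initially $G<1$. Also $G\to-P(1)$ at infinity, locally uniformly in time. The maximum principle gives $G\le1+C_*t\le2$. ∎

Along particles, density is therefore almost increasing and volume is almost decreasing:
$$\rho(m,t)\ge e^{-K/R}\rho(m,s),\qquad V(m,t)\le e^{K/R}V(m,s)\qquad(s\le t).\tag{4}$$
In particular $\rho\ge1/2$. Define
$$p=2-G\ge0,\qquad q=KV-V_t=\int_0^m(K-D)\frac{dm'}\rho .$$
The function $q$ is nonnegative and nondecreasing in $m$, and
$$-u=\frac q{3r^2}-\frac{Kr}3,\qquad \frac{|u|}r\le K+\frac qV.\tag{5}$$

The next lemma says that inward momentum can pass through a particle only by compressing it.

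**Lemma 2.** *Let $J(m,t)=-\int_0^mu\,dm'$. For $s\le t$,*
$$J(m,t)-J(m,s)\le r(m,s)^2\big(8\rho(m,t)^\beta+C_*\big).\tag{6}$$

*Proof.* Integration by parts and $p\ge0$ give
$$J_t=3r^2p-6\int_0^r p\,r'dr'\le3r^2p.$$
By (2), $p=2+P+\theta_t$. By (4) and $\gamma<\beta$, it follows that $\int_s^tp\le2\rho(m,t)^\beta+C_*$. Also $3r^2\le4r(m,s)^2$ on $[s,t]$. ∎

Now define
$$\psi(m,t)=-\int_{r(m,t)}^\infty\rho u\,dr,\qquad N(m,t)=2\int_0^t\!\int_{r(m,s)}^\infty\frac{\rho u^2}r\,dr\,ds,$$
$$Y(m,t)=2R^\beta+\int_{r(m,0)}^\infty\rho_0|u_0|\,dr+N(m,t),\qquad Z(t)=Y(0,t).$$
The function $Y$ is nonincreasing in $m$ and nondecreasing in $t$. The assumptions on the data and Cauchy–Schwarz give
$$\int_a^\infty\rho_0|u_0|\,dr\le\sqrt2\,RUa^{-1/2},\qquad \tfrac12RU\le Z(0)\le3RU.\tag{7}$$

**Lemma 3.** *We have*
$$\rho(m,t)^\beta\le2Y(m,t),\qquad\int_{r(m,t)}^\infty\rho|u|\,dr\le2Y(m,t),\tag{8}$$
*and, for $m<m'$,*
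$$\partial_t\big(Y(m,t)-Y(m',t)\big)\le4Y(m,t)\sup_{[m,m']}\frac{|u|}r.\tag{9}$$
*If $\rho(0,s)\le2$ for $s\le t$, then $\psi(0,t)\ge Z(t)/7$.*

*Proof.* Integrate $\rho\dot u=G_r$ from $r(m,t)$ to infinity, use (2), and integrate in time. This gives
$$(\theta+\psi)(m,t)=(\theta+\psi)(m,0)+N(m,t)+\int_0^t\big(P(1)-P\big)\,ds.\tag{10}$$
Since $\rho_0<R$ and $\rho\ge1/2$, we obtain $\rho^\beta+\psi\le Y$.

Fix $(m,t)$. Put $\hat\rho=\max\{R,\sup_{m'\ge m}\rho(m',t)\}$ and $I=\int_{r(m,t)}^\infty\rho u_+\,dr$. Use $u\le Kr$ for $r\le R$ and the energy bound for $r\ge R$:
$$I\le K\hat\rho R^2+(2RU^2)^{1/2}(\hat\rho/R)^{1/2}=o(1)\hat\rho^\beta.$$
Applying $\rho^\beta+\psi\le Y$ at all labels $m'\ge m$ gives $\hat\rho^\beta\le Y(m,t)+I$. Hence $\hat\rho^\beta\le2Y$ and $I=o(1)Y$. Since $\int_{r(m,t)}^\infty\rho|u|\,dr=\psi+2I$, (8) follows. Inequality (9) follows from (8) and the definition of $N$.

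Under the last hypothesis, (10) and (D4) give $\psi(0,t)\ge RU/2+N(0,t)-C_*$. By (7), this is at least $Z(t)/7$. ∎

**Lemma 4 (continuation).** *Suppose $T^*\le1/R$ and $r_0>0$. Then $\|\rho\|_{L^\infty}+\sup_{r\le r_0}|u|/r$ is unbounded on $[0,T^*)$.*

*Proof.* Suppose it is bounded. In this proof, constants may depend on the solution but not on time.

For $r\ge r_0$, the energy bound provides a point in each of $[r-r_0/2,r]$ and $[r,r+r_0]$ where $|u|\le C$. Integrating $(r^2u)_r\le Kr^2$ between these points and $r$ bounds $u(r)$ from both sides. Thus $u$ and $u/r$ are bounded everywhere.

By (2), the effective velocity $v=u+\theta_r/\rho=u+3r^2\theta_m$ satisfies
$$\dot v=\Big(\frac{2u}r-\frac{\gamma P}\nu\Big)(v-u).$$
So $v$, and hence $\nabla\rho$, is bounded in $L^2\cap L^\infty$.

In Eulerian variables,
$$\big|\partial_t\mathbf u-(\nu/\rho)\Delta\mathbf u\big|\le C\big(|\nabla\mathbf u|+|\nabla\rho|\big).$$
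The coefficient $\nu/\rho$ is bounded above and below and uniformly Lipschitz in $x$. For such coefficients, the $L^4_tW^{2,4}_x$ norm of a solution is controlled by its initial data and the $L^4_{t,x}$ norm of the source [20]. The term $\nabla\mathbf u$ is absorbed using $\|\nabla\mathbf u\|_4^2\le C\|\mathbf u\|_4\|\nabla^2\mathbf u\|_4$. Therefore $\nabla\mathbf u\in L^4(0,T^*;L^\infty)$.

Since $\rho$, $1/\rho$, $\nabla\rho$ and $\mathbf u$ are bounded, the Moser product and commutator inequalities give
$$\frac d{dt}\|(\rho-1,\mathbf u)\|_{H^5}^2+c\|\nabla\mathbf u\|_{H^5}^2\le C\big(1+\|\nabla\mathbf u\|_\infty^2\big)\|(\rho-1,\mathbf u)\|_{H^5}^2.$$
Gronwall's inequality contradicts the maximality of $T^*$. ∎

## 4. The core is not compressed

Let $a_n=4^{-n}$ for $n\in\mathbb Z$, and $t_0=0$. Given $t_n<T_0$, let $t_{n+1}$ be the first time in $[t_n,T_0)$ at which
$$\rho(m,t)\ge L\quad\text{for all }m\in[a_{n+1}^3,a_n^3].$$
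If there is no such time, set $t_{n+1}=T_0$ and stop.

We call $[t_n,t_{n+1}]$ *stage $n$*. Its *core* is the set of labels
$$m\le m_n:=a_{n+1}^3/2.$$
Define the continuous function $\sigma$ by $\sigma(0)=0$ and $\sigma'=a_n^{-2}$ during stage $n$.

**Lemma 5.** *Suppose $t_0<\dots<t_n<t\le t_{n+1}$, $t<T_0$, and $\sigma(t)\le1/R$. Then for each $k\le n$, in the core of stage $k$ and at all times $s\le t$ of that stage,*
$$|u|/r\le C_*a_k^{-2},\qquad V(m,s)=(1+o(1))m.\tag{11}$$
*In particular $\rho(0,s)=1+o(1)$ and $r(m_k,s)\ge\frac34a_{k+1}$.*

*Proof.* **The edge of the core.** Let $t_k\le s<t_{k+1}$. Some $m_*\in[2m_k,a_k^3]$ has $\rho(m_*,s)<L$. By (3) and Lemma 2, applied from time $0$, we have $J(m_*,s)\le C_*a_k^2$.

On the other hand, $r\le2a_k$ for $m\le m_*$. So (5) and the monotonicity of $q$ give
$$J(m_*,s)\ge\frac{m_k\,q(m_k,s)}{12a_k^2}-Ka_k^4.$$
Hence, throughout stage $k$,
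$$q(m_k,s)\le C_*a_k.\tag{12}$$

**A maximum principle inside.** We argue by continuity, assuming that $V\ge m/2$ in the successive cores up to the time considered. Define
$$W=\int_0^m\frac{dm'}{\nu\rho},\qquad X=\int_0^m\frac{p\,dm'}{\nu\rho}=\int_0^m\frac{2+P}\nu\,\frac{dm'}\rho-V_t.$$
The labels in $[0,m]$ with $\rho>4$ have volume at most $m/4$, so the others have volume at least $m/4$. Since also $V\le2m$,
$$V/C_*\le W\le V/\nu_0,\qquad q-KV\le X\le q.\tag{13}$$
It follows that $\int_0^m|D|\,dm'/\rho\le q+KV\le X+C_*W$.

For $f=1/\nu$ and for $f=(2+P)/\nu$, we have $(f/\rho)_t=(f-\rho f')D/\rho$ and $|f-\rho f'|\le C_*$. Moreover $V_{tt}=6ru^2-9r^4p_m$. Thus, for some $C_1=C_1(\beta,\gamma,\nu_0)$,
$$X_t\le9r^4p_m+C_1(X+W),\qquad|W_t|\le C_1(X+W).$$

By (3), (12) and (13), there is $\Gamma=\Gamma(\beta,\gamma,\nu_0)\ge1$ such that $X\le\Gamma W$ initially, and $X\le\Gamma a_k^{-2}W$ at $m=m_k$ during stage $k$. In stage $k$ put
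$$\alpha(s)=\Gamma a_k^{-2}e^{8C_1\Gamma\sigma(s)},\qquad\Phi=X-\alpha W.$$
For large $R$ we have $1\le\alpha\le2\Gamma a_k^{-2}$, so $\alpha'\ge C_1(1+\alpha)^2$.

We have $\Phi\le0$ at $m=0$ and at $m=m_k$. Since $\Phi_m=(p-\alpha)/(\nu\rho)$, at an interior maximum in $m$ we have $p=\alpha$ and $p_m\le0$. There,
$$\Phi_t\le C_1(1+\alpha)\Phi+\big(C_1(1+\alpha)^2-\alpha'\big)W\le C_1(1+\alpha)\Phi.$$
So $\Phi\le0$ persists during each stage. It also persists from one stage to the next, because $\alpha$ increases and the core shrinks.

By (13) and (5), $|u|/r\le C_*a_k^{-2}$. As the cores are nested,
$$\big|\log\big(V(m,s)/V(m,0)\big)\big|\le C_*\sigma(s)=o(1).$$
This improves the assumption $V\ge m/2$ and proves (11). ∎

## 5. Induction on scales

For $n\ge0$ put $Z_n=Z(t_n)$. For $-j\le n<0$ put $t_n=0$ and $Z_n=g^nZ_0$. The density, mass and time scales of the wall are
$$R_n=Z_n^{1/\beta},\qquad M_n=R_na_n^3,\qquad\tau_n=R_na_n^2/Z_n.$$
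By (7) and the choice of $\Lambda$, we have $Z_n\ge2R^\beta$, so $R_n\ge R$. Whenever $Z_k\le Z_{k+1}\le BZ_k$,
$$\frac1{64}\le\frac{M_{k+1}}{M_k}\le\frac{1+\varepsilon}{64},\qquad\frac1{16B}\le\frac{\tau_{k+1}}{\tau_k}\le\frac1{16}.\tag{14}$$

**Proposition 6.** *For every $n\ge0$ we have $t_0<\dots<t_n<T_0$. For $0\le k<n$,*

**(a)** $gZ_k\le Z_{k+1}\le BZ_k$ *and* $B^{-2}\tau_k\le t_{k+1}-t_k\le400\tau_k$.

*For $-j\le k\le n$,*

**(b)** $V(M_k,t)\le8a_k^3$ *for* $t_k\le t<T_0$;

**(c)** $\rho(m,t_k)^\beta\ge\delta Z_k\,m/M_k$ *for* $a_{k-j-1}^3\le m\le M_k$;

**(d)** $Y(M_k,t_n)\le B^7Z_k$.

Statement (b) says that the wall has arrived at scale $a_k$, and (c) says that it is dense. Statement (d) says that little impulse is left at larger scales.

*Proof.* **The case $n=0$.** For $-j\le k\le0$ we have $R\le R_k\le(3\Lambda)^{1/\beta}R\le2R$. So (b) follows from (3) and (4). Also $V(M_k,0)\ge M_k/R\ge a_k^3$, and (7) gives
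$$Y(M_k,0)\le2R^\beta+\sqrt2\,RU\,2^k\le4Z_k.\tag{15}$$
This proves (d).

Statement (c) holds for every $k\le j$ as soon as $Z_k\le B^jZ_0$. Indeed, the labels concerned lie in $[64,R^3]$. By (3), (4) and (7),
$$\rho^\beta\ge R^\beta/2\ge Z_0/(6\Lambda)\ge\delta Z_k.\tag{16}$$

**The inductive step.** Assume the proposition for $n$. By (a),
$$800\sum_{k=0}^n\frac{\tau_k}{a_k^2}\le800\sum_{k\ge0}(g^kZ_0)^{-1/2}\le\frac1{2R}.\tag{17}$$
So Lemma 5 applies to the completed stages. Together with (3) when $n=0$, it gives
$$V(a_n^3/2,t_n)=(1+o(1))a_n^3/2.\tag{18}$$
If $t_{n+1}=t_n$, the left side would be at most $2a_{n+1}^3+a_n^3/L$. This contradicts (18), so $t_{n+1}>t_n$.

We claim that for $t\in[t_n,t_{n+1}]$ with $t<T_0$,
$$Z(t)\le BZ_n,\qquad t-t_n\le400\tau_n,\qquad Y(M_k,t)\le B^7Z_k\quad(-j\le k\le n).\tag{19}$$
By continuity, it suffices to prove (19) assuming the same inequalities with doubled right sides. Under this assumption, (17) gives $\sigma(t)\le1/(2R)$, so Lemma 5 applies. By (8) and the choice of $j$, up to time $t$,
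$$\rho\le(4B)^{1/\beta}R_n\le2R_n,\qquad Y(M_{n-j},\cdot)\le2B^7g^{-j}Z_n\le Z_n/100.\tag{20}$$

**Step 1: the wall is almost incompressible.** Let $-j\le k<l\le n$ with $l-k\le j$. For $m\ge M_l$ and $s\le t$, (8) gives
$$\rho^\beta\le4B^7Z_l\le4B^{7+j}Z_k.$$
Thus $\rho\le(1+\varepsilon)R_k$ there. Taking $l=k+1$ and using (14),
$$V(M_k,s)\ge a_k^3/2\qquad(-j\le k<n,\ s\le t).\tag{21}$$

Now let $M_l\le m\le M_k$ and $t_l\le s\le t$. Choose $i$ with $k\le i<l$ and $M_{i+1}\le m\le M_i$. For large $R$, $M_{i+1}\ge Ra_{i+1}^3\ge a_{i-j-1}^3$. So (c) at index $i$, (4) and (14) give $\rho^\beta\ge\delta Z_k/128$. Hence $\rho\ge(1-\varepsilon)R_k$.

The volume of $[M_l,M_k]$ therefore varies by at most $\varepsilon a_k^3$ on $[t_l,t]$. By (b), the volume of $[0,M_l]$ decreases by at most $8a_l^3$. Since $q=KV-V_t$ and $a_k^3\le64^ja_l^3$,
$$\int_{t_l}^tq(M_k,s)\,ds\le8a_l^3+(\varepsilon+o(1))a_k^3\le9a_l^3.\tag{22}$$

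**Step 2: the bound on $Z$.** Use (11) in the core. On $[m_n,M_{n-j}]$, use (5), (22) and $r\ge3a_n/16$. This gives
$$\int_{t_n}^t\sup_{m\le M_{n-j}}\frac{|u|}r\,ds\le o(1)+9\,(16/3)^3\le1400.$$
Apply (9) with $m=0$ and $m'=M_{n-j}$. By (20) and Gronwall's inequality,
$$Z(t)\le1.01\,e^{5600}Z_n\le BZ_n.$$

**Step 3: the stage is short.** Let $s\in[t_n,t]$. Lemmas 3 and 5 give $\psi(0,s)\ge Z_n/7$.

By (8) and (20), the labels $m\ge M_{n-j}$ contribute at most $Z_n/50$ to this integral. By (11), the core contributes at most
$$\int_0^{m_n}\frac{|u|}{r^2}\,dm\le C_*a_n^{-2}\int_0^{m_n}m^{-1/3}dm\le C_*=o(1)Z_n.$$
The remaining labels must contribute at least $Z_n/10$. By (5) and (20),
$$\frac{Z_n}{10}\le\frac{2R_n}3\,q(M_{n-j},s)\int_{3a_n/16}^\infty\frac{dr}{r^2}\le\frac{4R_n}{a_n}\,q(M_{n-j},s).$$
Integrating and using (22) gives $t-t_n\le360\tau_n$.

Dimension three is essential here. In two dimensions the corresponding integral is $\int dr/r$, and the constant would grow with $j$.

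**Step 4: the outer impulse.** Put $h_k=Y(M_k,t)/Z_k$. We must show $h_k\le B^7$. For $k\ge n-6$, this follows from Step 2 and (a).

Consider $k=-j$. We have $t\le1000\tau_0\le4000/U$. The energy bound, (21) and (7) give
$$N(M_{-j},t)\le8RU^2\,t\,64^{-j}\le64000\,Z_{-j}.$$
With (15), this gives $h_{-j}\le B^7$.

Next let $-j\le k\le n-7$. By (5), (21), and (22) with $l=k+7$,
$$4\int_{t_{k+7}}^t\sup_{[M_{k+1},M_k]}\frac{|u|}r\,ds\le o(1)+72\cdot64^{-6}\le10^{-8}.$$
So (9) yields
$$(1-10^{-8})\,Y(M_{k+1},t)\le Y(M_k,t)+Y(M_{k+1},t_{k+7}).$$
If $k+7\ge0$, the last term is at most $Z_{k+7}\le B^6Z_{k+1}$. Otherwise it is at most $4Z_{k+1}$, by (15). In both cases,
$$(1-10^{-8})h_{k+1}\le h_k/g+B^6.$$
Since $1-10^{-8}-1/g>10^{-8}>1/B$, the bound $h_k\le B^7$ implies $h_{k+1}\le B^7$. This completes the proof of (19).

**Step 5: the stage is completed.** Suppose $t_{n+1}=T_0$. By (17) and (19), $T_0\le1/(2R)$, so $T_0=T^*$. But $\rho$ is bounded by (20), and $|u|/r$ is bounded for $r\le3a_n/16$ by Lemma 5. This contradicts Lemma 4.

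Hence $t_{n+1}<T_0$. Now (19) gives the upper bounds in (a). It also gives (d) for $n+1$, the new case $k=n+1$ being immediate from $Y\le Z$.

**Step 6: proof of (b).** At time $t_{n+1}$, split $[0,M_{n+1}]$ into three sets.

- The labels $m\le a_{n+1}^3$ have volume at most $(1+o(1))a_{n+1}^3$, by (3) and (4).
- In $[a_{n+1}^3,a_{n-j-1}^3]$, the labels $m\le1$ have density at least $L/2$, by (4) and the definition of the stages. Their volume is at most $2a_{n-j-1}^3/L=a_{n+1}^3$. Labels $m>1$ occur here only if $n\le j$, and by (3) their volume is $o(1)a_{n+1}^3$.
- By (c) at index $n$ and (14), the remaining labels have volume at most
$$\frac{1+o(1)}{\delta^{1/\beta}R_n}\int_0^{M_{n+1}}\Big(\frac m{M_n}\Big)^{-1/\beta}dm\le(1+\varepsilon+o(1))\,a_{n+1}^3.$$

The total is at most $4a_{n+1}^3$. With (4), this proves (b) for $k=n+1$.

**Step 7: the impulse grows.** By (18), every label in $[a_n^3/2,M_{n+1}]$ has $r\ge\frac34a_n$ at time $t_n$. By Step 6, it has $r\le\frac12a_n$ at time $t_{n+1}$. Thus
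$$r(m,t_n)-r(m,t_{n+1})\ge a_n/4\qquad(a_n^3/2\le m\le M_{n+1}).\tag{23}$$
This interval of labels has length at least $R_na_n^3/128$. On it, $r^3\le8a_n^3$ during the stage. Write $\Delta=t_{n+1}-t_n$. Cauchy–Schwarz in time gives
$$Z_{n+1}-Z_n=\frac23\int_{t_n}^{t_{n+1}}\!\!\int_0^\infty\frac{u^2}{r^3}\,dm\,ds\ge\frac23\cdot\frac{R_n}{1024}\cdot\frac{a_n^2}{16\Delta}\ge\frac{Z_n\tau_n}{25000\,\Delta}.$$
Since $\Delta\le400\tau_n$, we get $Z_{n+1}\ge gZ_n$. Since $Z_{n+1}\le BZ_n$, we get $\Delta\ge B^{-2}\tau_n$. This proves (a).

**Step 8: the new wall is dense.** It remains to prove (c) for $k=n+1$. By (16), we may assume $n\ge j$. Let $a_{n-j}^3\le m\le M_{n+1}$. Put $w_k=a_k/\tau_k$, so that $w_{k+1}\ge4w_k$ by (14).

By (23) and (4),
$$\int_{t_n}^{t_{n+1}}J(m,s)\,ds=\int_0^m\big(r(m',t_n)-r(m',t_{n+1})\big)\,dm'\ge\Big(m-\frac{a_n^3}2\Big)\frac{a_n}4-o(1)a_n^4\ge\frac{ma_n}{10}.$$
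So $J(m,s')\ge mw_n/4000$ at some time $s'$ in stage $n$.

In the earlier stage $l=n-j$, (b) gives $r(m,\cdot)\le2a_l$, so the corresponding integral is at most $2ma_l$. By (a), at some time $s''$ in stage $l$,
$$J(m,s'')\le2B^2mw_l\le2B^24^{-j}mw_n\le mw_n/8000.$$

Apply Lemma 2 between $s''$ and $s'$. Since $r(m,s'')\le2\cdot4^ja_n$ and $w_n/a_n^2=Z_n/M_n$,
$$8\rho(m,s')^\beta+C_*\ge\frac1{32000\cdot16^j}\,\frac{Z_nm}{M_n}.$$
Here $Z_nm/M_n\ge Z_n/R_n\ge R^{\beta-1}$, so $C_*$ is absorbed for large $R$. By (4), (a) and (14),
$$\rho(m,t_{n+1})^\beta\ge\frac1{10^6\,16^j}\,\frac{Z_nm}{M_n}\ge\delta\,\frac{Z_{n+1}m}{M_{n+1}}.$$
This is (c), and the induction is complete. ∎

## 6. Proof of the theorem

By (a) and (17), the times $t_n$ increase to a limit that is at most $1/(2R)$. By (a), (c) and (4),
$$\|\rho(t)\|_\infty^\beta\ge\tfrac12\delta g^nZ_0\qquad(t_n\le t\le t_{n+1}).$$
So this limit is $T^*$. The bounds $T^*\le1/(2R)$ and $E(0)<RU^2$ are independent of $A\in(0,1]$, as required in Section 2.

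For $t$ in stage $n$, (a) and (14) give
$$T^*-t\ge B^{-2}\tau_{n+1}\ge B^{-2}(16B)^{-n-1}\tau_0.$$
This proves assertion 1, with $\kappa=\log g/(\beta\log(16B))$.

The bounds $\rho\ge1/2$ and $\rho(0,t)\le2$ follow from (4) and Lemma 5. For $t\ge t_k$, (b) shows that points with $|x|\ge2a_k$ have labels $m\ge M_k$. By (8) and (d), $\rho^\beta\le2B^7Z_k$ there. This proves assertion 2.

Finally, by (23) and (a), there is a time $s_n$ in stage $n$ with $\|\mathbf u(s_n)\|_\infty\ge a_n/(1600\tau_n)$. Since $T^*-s_n\ge\tau_n/(16B^3)$,
$$(T^*-s_n)\|\mathbf u(s_n)\|_\infty^2\ge c\,\frac{a_n^2}{\tau_n}=c\,Z_n^{1-1/\beta}\longrightarrow\infty.$$
This proves assertion 3. ∎
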